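\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{q}{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\re}{\operatorname{Re}}

\title{Uniqueness of the measure of maximal entropy for the classical and the strongly dissipative H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
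\maketitle

\begin{abstract}
We prove that the real H\'enon map with the classical parameters $a=1.4$, $b=0.3$ has a unique measure of maximal entropy (m.m.e.), which is Bernoulli and exponentially mixing. The proof needs no computer assistance and covers an explicit unbounded region of parameters. We also prove that for $|b|$ smaller than a universal constant, every H\'enon map with positive entropy has a unique m.m.e. No parameter exclusion and no transitivity assumption is needed.
\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The invariant measures of largest entropy tell us where the orbit complexity of a system is concentrated. To decide whether there is only one of them, one needs global information on the dynamics. Such information is hard to get even for a map given by a short formula.

A basic example is the H\'enon family. For $a\in\R$ and $b\neq0$, let
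\[
\begin{array}{rcc}
f_{a,b}:\R^2&\longrightarrow&\R^2\\
(x,y)&\mapsto&(a-x^2+by,\;x).
\end{array}
\]
For $a\ne 0$ this map is linearly conjugate to H\'enon's original $(X,Y)\mapsto(1-aX^2+Y,\,bX)$, with the same $a$ and $b$. In \cite{henon}, H\'enon observed numerically a strange attractor for the \textbf{classical parameters} $(a,b)=(1.4,0.3)$.

Benedicks and Carleson proved in \cite{BC} that strange attractors do occur, for a positive measure set of parameters with $a$ close to $2$ and $b$ extremely small. Much less is known at the classical parameters. There is a transverse homoclinic point \cite{MS}, and a computer assisted proof shows that the entropy is larger than $0.464$ \cite{NBGM}. But there are numerical indications that tiny perturbations create sinks \cite{GT}, so one should not count on the attractor being transitive.

The purpose of this paper is to prove the uniqueness of the measure of maximal entropy for H\'enon maps, by arguments which are not affected by sinks or tangencies.

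\subsection*{Measures of maximal entropy and main results}

Every invariant probability measure of $f=f_{a,b}$ is supported on the compact set $K\subset\R^2$ of points with bounded orbit. We write $\htop(f)$ for the topological entropy of $f|_K$, or $0$ if $K$ is empty.

\begin{definition}
A \textbf{measure of maximal entropy} (\textbf{m.m.e.}) is an invariant probability measure $\mu$ such that $h_\mu(f)=\htop(f)$.
\end{definition}

Suppose that $\htop(f)>0$. A m.m.e. exists by Newhouse \cite{newhouse}, and there are finitely many ergodic ones by Buzzi, Crovisier and Sarig \cite{BCS1}. For the quadratic family, which is the limit $b=0$, uniqueness was proved by Hofbauer \cite{hofbauer}. For $b\neq0$, outside uniform hyperbolicity, we know of the following cases.
\begin{itemize}
\item If $\htop(f)=\log2$, uniqueness follows from the complex theory of Bedford, Lyubich and Smillie \cite{BLS}. See also \cite{ST}.
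\item Answering a question of Lyubich and Pesin, Berger \cite{berger} proved uniqueness and exponential mixing for the strongly regular parameters. They are selected by a parameter exclusion near $(2,0)$.
\item Uniqueness holds when there is a transitive global attractor \cite{BCS1}. By the same paper it persists under small perturbations of a diffeomorphism.
\end{itemize}
None of these criteria is known to apply to the classical parameters. Consider the region
\[
\cP=\left\{(a,b):\ 0<b\le\tfrac13,\quad a\ge\max\{1.4,\ 1.55-\tfrac b2\}\right\},
\]
which contains $(1.4,0.3)$. For these parameters $f_{a,b}$ has one fixed point $P$ with positive coordinates, and it is a saddle.

\begin{maintheorem}\label{thm.A}
For every $(a,b)\in\cP$, and in particular for the classical parameters, $f_{a,b}$ has a unique m.m.e. This measure is Bernoulli, it is exponentially mixing for H\"older observables, and its support is the homoclinic class of $P$.
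\end{maintheorem}

For small $b$ the constant $1.55$ is almost optimal for mixing, since the quadratic map exchanges two intervals until $a=1.5436\ldots$ Our second result removes every restriction on $a$, and on the orientation, when the dissipation is strong.

\begin{maintheorem}\label{thm.B}
There exists $b_0>0$ such that for every $a\in\R$ and $0<|b|<b_0$, either $\htop(f_{a,b})=0$ or $f_{a,b}$ has a unique m.m.e.
\end{maintheorem}

The constant $b_0$ does not depend on $a$, so the result holds all the way down to the boundary of chaos. The proof relies on a general statement. Let $I\subset\operatorname{int}I'$ be compact intervals and $B=I\times I'$. To a map $g:I\to\operatorname{int}I$ we associate the \textbf{degenerate map} $G(x,y)=(g(x),x)$ of $B$.

\begin{maintheorem}\label{thm.C}
Let $g:I\to\operatorname{int}I$ be a $C^\infty$ map with positive entropy and a unique m.m.e. Then every embedding of $B$ which is sufficiently $C^\infty$-close to $G$ has a unique m.m.e.
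\end{maintheorem}

\subsection*{Comments and strategy of the proofs}

We use the strategy by which Obata \cite{obata} proved uniqueness for the standard map. He shows that all measures above an entropy threshold have stable and unstable manifolds so long that they must cross. Hence these measures are homoclinically related. An explicit horseshoe puts the topological entropy above the threshold, and the criterion of \cite{BCS1} concludes. His estimates come from a large parameter, through Pliss lemma and the stable manifold theorem of Crovisier and Pujals \cite{CP}.

In Theorem \ref{thm.A} there is no large parameter, and the threshold is $\frac12\log2$. The new ingredient is the \emph{parity} of the first time an orbit enters the half-space $\{\re x<0\}$. This time is discontinuous, but we prove that it only jumps by even numbers, both for real orbits and for bounded complex orbits. So we can count periodic points with prescribed parities by letting $a\to+\infty$. We find at most $2^{N/2}$ of them in period $N$. Above the threshold the parity must therefore change along unstable manifolds, and this forces them to reach $W^s(P)$. Continuation from $a=+\infty$ is the anti-integrable method, see \cite{AA,SDM}.

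For stable manifolds, large entropy gives large exponents, and then Wiman's theorem shows that they are unbounded. This use of Wiman's theorem is due to Dujardin and Lyubich \cite{DL} and to \cite{CP}, for $|b|<\frac14$. The large exponents let us reach $b=\frac13$. An unbounded stable manifold has to leave a region bounded by arcs of $W^u(P)$ and $W^s(P)$, similar to the one used in \cite{BC}.

Theorem \ref{thm.C} stays closer to \cite{obata}. Pliss lemma gives long, almost vertical, stable manifolds at half of the points. Long unstable manifolds come from Yomdin theory, in the spirit of \cite{BCS1,BLY}. The perturbation results in those papers need the limit map to be a diffeomorphism. Finally, the renormalization theory of \cite{CEK,CLM} makes Theorem \ref{thm.C} uniform near the boundary of chaos.

\subsection*{Questions and remarks}

We do not cover the whole family, and our $b_0$ is not explicit. The sign of $b$ is used in an essential way in Lemma \ref{lem.graph}. For $b<0$, the two fixed points could have different homoclinic classes with the same entropy.

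\begin{q}
Is there a real H\'enon map with positive entropy and two ergodic m.m.e.? Can this happen for $b>0$?
\end{q}

\subsection*{Organization of the paper}

Section \ref{sec.prel} collects the general results that we use. Sections \ref{sec.parity} and \ref{sec.hom} contain the estimates for parameters in $\cP$, and Theorem \ref{thm.A} is proved in Section \ref{sec.A}. Theorems \ref{thm.C} and \ref{thm.B} are proved in Sections \ref{sec.C} and \ref{sec.B}, which do not depend on Sections \ref{sec.parity}--\ref{sec.A}.

\section{Preliminaries}\label{sec.prel}

\subsection{Homoclinic relations and m.m.e.}

A \textbf{disc map} is a $C^\infty$ embedding $F$ of a compact rectangle into its interior. After rounding the corners, it extends to a diffeomorphism of the sphere whose only additional recurrent point is a source. So the results for closed surfaces apply to it.

By Ruelle's inequality, an ergodic measure $\mu$ with positive entropy has exponents $\lambda^-(\mu)<0<h_\mu(F)\le\lambda^+(\mu)$. Two saddle periodic orbits are \textbf{homoclinically related} if the unstable manifold of each one has a transverse intersection with the stable manifold of the other. In \cite[Section 2.4]{BCS1} this is extended to an equivalence relation $\sim$ between ergodic measures of saddle type. We write $\cO(p)$ for the orbit of $p$. A \textbf{horseshoe} is an infinite, transitive, locally maximal, totally disconnected hyperbolic set.

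\begin{theorem}[Corollary 3.3 in \cite{BCS1}; Theorems A and E in \cite{BCS2}]\label{thm.criterion}
Let $F$ be a disc map with positive entropy. Two homoclinically related ergodic m.m.e. are equal. If an ergodic m.m.e. is homoclinically related to a fixed point, then it is Bernoulli and exponentially mixing for H\"older observables, and its support is the homoclinic class of that point.
\end{theorem}

\begin{theorem}[Katok; Theorem 2.12 in \cite{BCS1}]\label{thm.katok}
Let $\mu$ be an ergodic measure of a disc map with $h_\mu(F)>0$, and let $\varepsilon>0$. There is a horseshoe with entropy larger than $h_\mu(F)-\varepsilon$ such that each of its ergodic measures is homoclinically related to $\mu$, is $\varepsilon$-close to $\mu$ in the weak$^*$ topology, and has exponents $\varepsilon$-close to those of $\mu$.
\end{theorem}

\begin{theorem}[Dynamical Sard lemma, Section 4 in \cite{BCS1}]\label{thm.sard}
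Let $\Lambda$ be a horseshoe of a disc map, $\nu$ the m.m.e. of $\Lambda$, and $\gamma$ a $C^\infty$ curve. For $\nu$-almost every $z$, the manifolds $W^s(z)$ and $W^u(z)$ are nowhere tangent to $\gamma$.
\end{theorem}

\begin{corollary}\label{cor.cross}
Let $p$ be a periodic point in a horseshoe $\Lambda$, and $q$ a periodic saddle. Suppose that $W^u(z)$ meets $W^s(q)$ for every $z\in\Lambda$ close to $p$ whose forward and backward orbits are dense in $\Lambda$. Then $W^u(\cO(p))\pitchfork W^s(q)\neq\emptyset$. The same holds with $s$ and $u$ exchanged.
\end{corollary}

\begin{proof}
These points $z$ form a set of positive $\nu$-measure, so for one of them the intersection is transverse. Every compact arc of $W^u(z)$ is a $C^1$-limit of arcs of $W^u(\cO(p))$.
\end{proof}

The next result does not require invertibility.

\begin{theorem}[Yomdin theory, \cite{newhouse,buzzi}]\label{thm.yomdin}
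Let $F_j\to G$ in the $C^\infty$ topology be maps of a rectangle into its interior.
\begin{enumerate}
\item For each $\chi>0$ there is $\varepsilon>0$ such that, for all $j$, $n$ and $\delta>0$, every $(n,\varepsilon)$-Bowen ball of $F_j$ is covered by $C(j,\delta)e^{\chi n}$ $(n,\delta)$-Bowen balls.
\item If $\mu_j$ is $F_j$-invariant and $\mu_j\to\mu$, then $\limsup h_{\mu_j}(F_j)\le h_\mu(G)$.
\end{enumerate}
\end{theorem}

\subsection{H\'enon maps as disc maps}\label{sec.cutoff}

Let $|b|\le\frac13$ and let $a$ vary in a bounded set. Take $\rho$ large, and an even $C^\infty$ function $\omega$ which is nondecreasing in $|x|$, equal to $x^2$ for $|x|\le\rho$, and equal to $\rho^2+1$ for $|x|\ge\rho+1$. Then $\tilde f(x,y)=(a-\omega(x)+by,x)$ is a disc map on a large rectangle.

Along a bounded full orbit of $\tilde f$, the first coordinates $x_n$ verify $|x_n|\le\frac32(|a|+\rho^2+1)$. Hence $|x_n|\ge\rho$ implies $x_{n+1}<-\rho-1$, and then the orbit converges to a fixed sink. The other bounded orbits of $\tilde f$ are exactly the orbits of $K$. So, apart from this sink, $f$ and $\tilde f$ have the same ergodic measures and the same heteroclinic orbits. We may therefore apply the results above to $f$.

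\section{Estimates on the parity of orbits}\label{sec.parity}

In Sections \ref{sec.parity}--\ref{sec.A} we fix $(a,b)\in\cP$ and write $f=f_{a,b}$. Notice that $(a',b)\in\cP$ for every $a'\ge a$. The goal of this section is to prove Propositions \ref{prop.count} and \ref{prop.entropy}.

For $z\in\C^2$ write $f^n(z)=(z_n,z_{n-1})$, so that
\begin{equation}\label{eq.rec}
z_{n+1}=a-z_n^2+bz_{n-1}.
\end{equation}
If $z$ is real we write $x_n$ instead of $z_n$. Set
\[
R=\tfrac32+\tfrac38a,\qquad\text{so that}\qquad R^2-a-\tfrac43R=\left(\tfrac38a-\tfrac12\right)^2>0.
\]
By \eqref{eq.rec}, every bounded orbit in $\C^2$ verifies $\sup|z_n|<R$.

We have $P=(\alpha,\alpha)$, where $\alpha^2+(1-b)\alpha=a$. Write $a=1.55-\frac b2+r$, with $r\ge0$. Substitution in $t^2+(1-b)t$ gives
\begin{equation}\label{eq.alpha}
0.84<\alpha\le0.842+0.15b+r.
\end{equation}
The point $P$ has an eigenvalue $\lambda<-1$ and an eigenvalue in $(0,1)$.

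\begin{definition}
Let $\ell(z)=\inf\{n\ge0:\re z_n<0\}$. The point $z$ is \textbf{even} (\textbf{odd}) if $\ell(z)$ is finite and even (odd).
\end{definition}

\subsection{Continuity of the parity}

\begin{lemma}\label{lem.key}
Suppose that $\re z_0=0$, and that either $|z_{-2}|\le R$, or $z$ is real and $z_{-2}\le R$. Then $\ell(z)\in\{2,4\}$.
\end{lemma}

\begin{proof}
Write $z_n=u_n+iv_n$, $z_0=it$, $a=1.4+s$ and $c=R/3=0.675+s/8$. Observe that $s\ge0$ and $c\le a/2$. Since $z_{-1}^2=a-it+bz_{-2}$, in both cases
\begin{equation}\label{eq.past}
|z_{-1}|^2\le a+c+\frac{t^2}{2a}\le\left(1.45+0.4s+\frac{t^2}8\right)^2.
\end{equation}
In the first case $u_{-1}^2\ge a-c\ge a/2$ and $2|u_{-1}v_{-1}|\le|t|+c$. Hence $v_{-1}^2\le t^2/a+c/2$, and this is trivially true in the second case.

We have $z_1=a+t^2+bz_{-1}$. With $m=1.4-1.45b>0.91$, we get
\[
u_1\ge m+0.85s+0.95t^2,\qquad v_1^2\le0.0375+0.007s+0.08t^2.
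\]
Therefore
\[
u_2=a-u_1^2+v_1^2\le1.4375-m^2-0.5s-1.6t^2\le1.8b-0.5s-1.6t^2.
\]
For the last inequality, notice that $m^2+1.8b$ decreases with $b$ and exceeds $1.44$ at $b=\frac13$. If $u_2<0$, then $\ell(z)=2$.

Suppose that $u_2\ge0$. Then $u_2\le1.8b\le0.6$, $s\le1.2$ and $t^2\le0.375$, which gives $|v_1|\le0.3$. Thus
\begin{align*}
u_3&=a-u_2^2+v_2^2+bu_1\ge a+v_2^2-3.24b^2+0.9b\ge a-0.06+v_2^2,\\
v_3^2&=(bv_1-2u_2v_2)^2\le(0.1+1.2|v_2|)^2\le0.03+2.16v_2^2.
\end{align*}
In particular $u_3>0$ and $u_3^2\ge(a-0.06)^2+2.68v_2^2$. Since $a\ge1.4$,
\[
u_4=a-u_3^2+v_3^2+bu_2\le a-(a-0.06)^2+0.23<0.
\]
Hence $\ell(z)=4$.
\end{proof}

Let $\cD$ be the set of real points with $x_{-1}\le R$ and $x_{-2}\le R$.

\begin{lemma}\label{lem.cont}
Suppose that $z\in\C^2$ has a bounded orbit, or that $z\in\cD$. If $\ell(z)<\infty$, then $\ell$ is finite and has constant parity near $z$, also under small changes of $a$. If $\ell(z)=\infty$, then $\re z_n>0$ for all $n\ge0$.
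\end{lemma}

\begin{proof}
Let $0\le k<\ell(z)$ be such that $\re z_k=0$. Lemma \ref{lem.key} applies to $f^k(z)$. Indeed, if $z\in\cD$, then by induction $x_n^2\le a+bx_{n-1}<R^2$ for $0\le n<k$. Hence $\ell(z)-k\in\{2,4\}$, which proves the second claim. If $\ell(z)<\infty$, then after a small perturbation $\ell$ is equal to $\ell(z)$ or to one of these integers $k$.
\end{proof}

\subsection{Real orbits}

\begin{lemma}\label{lem.real}
Let $z$ be a real point.
\begin{enumerate}
\item If $\ell(z)=\infty$, then $z\in W^s(P)$.
\item If $z\ne P$ and $x_0\le\alpha\le\max\{x_{-1},x_1\}$, then $z$ is even.
\item If $f^{-n}(z)$ tends to $K$ as $n\to+\infty$ and $x_0\ge0$, then $|x_n|<R$ for all $n<0$. In particular $z\in\cD$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Since $0\le x_{n+1}\le a+bx_{n-1}$, the forward orbit is bounded. Let $m=\liminf x_n\ge0$ and $M=\limsup x_n$. By \eqref{eq.rec},
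\[
M^2\le a-m+bM\quad\text{and}\quad m^2\ge a-M+bm.
\]
If $M>m$, subtraction gives $M+m\le1+b$. Then $a\le m^2-(1+b)m+1+b\le\frac43$, which is false. So $x_n$ converges, and the limit is $\alpha$.

2. We may suppose that $x_0\ge0$. The numbers $d_n=x_n-\alpha$ verify
\[
d_{n+1}=-(x_n+\alpha)d_n+bd_{n-1}.
\]
Hence $d_0\le0\le d_1$, and they are not both zero. By induction the signs of $d_n$ alternate for $0\le n\le\ell(z)$. So $x_n\ge\alpha$ for the odd $n$ in this range, and $\ell(z)$ cannot be odd. If $\ell(z)=\infty$, then $d_2\neq0$ and $|d_{n+2}|\ge2\alpha^2|d_n|$ for $n\ge1$. Since $2\alpha^2>1$, this contradicts item 1.

3. We have $|x_n|<R$ for $n$ close to $-\infty$. Suppose that $n$ is the first index with $|x_n|\ge R$. Then $x_{n+1}\le a-x_n^2+\frac13|x_n|<-|x_n|$, and by induction all later terms are negative. Hence $n\ge0$.
\end{proof}

Define $\eta=(a+0.95b)^2-a$.

\begin{lemma}\label{lem.fold}
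Let $z$ be a real point.
\begin{enumerate}
\item If $x_0=0\le x_{-1}$ and $x_{-3}\le R$, then $x_2\le-\eta<0$.
\item If $x_{-1}\le-\eta$ and $x_{-2}\le R$, then $z$ is even. If moreover $r>0.412$, then $\ell(z)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. We have $x_{-2}^2\le a+bR$. As in \eqref{eq.past}, this gives $|x_{-2}|\le1.45+0.4(a-1.4)$. Hence $x_{-1}^2=a+bx_{-2}>0.91>0.95^2$. So $x_1\ge a+0.95b$ and $x_2=a-x_1^2\le-\eta$.

2. Since $a+0.95b=1.55+0.45b+r$, we have $\eta\ge0.8525+1.895b+2.1r$. Therefore
\[
\eta^2\ge0.726+3.2b+3.5b^2+3.5r,\qquad a+bR\le1.55+1.59b+1.125r,
\]
and
\[
x_0\le a+bR-\eta^2\le0.824-1.6b-3.5b^2-2r.
\]
If $x_0<0$, then $\ell(z)=0$. Suppose that $x_0\ge0$. Then $b<0.31$ and $r\le0.412-0.8b$, so that $x_{-1}^2\le a+bR<1.5^2$. Using $3.5b^2\ge0.48b-0.017$, we obtain
\[
x_0^2\le(0.841-2.08b)^2\le0.708-2.15b.
\]
By convexity, it is enough to check the last inequality at $b=0$ and $b=0.31$. Finally,
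\[
x_1=a-x_0^2+bx_{-1}\ge0.842+0.15b+r.
\]
By \eqref{eq.alpha} we have $x_0<\alpha\le x_1$, and item 2 of Lemma \ref{lem.real} applies.
\end{proof}

\subsection{Periodic points and entropy}

The fixed points of $f^N$ in $\C^2$ correspond to the zeros of
\[
\Phi_a:\C^{\Z/N\Z}\to\C^{\Z/N\Z},\qquad\Phi_a(z)_n=z_n^2+z_{n+1}-bz_{n-1}-a.
\]
The zeros are bounded, locally uniformly in $a$, so there are finitely many. Fix $N$ and put $z_n=\sqrt a\,\zeta_n$. As $a\to+\infty$ the equations converge to $\zeta_n^2=1$. By the implicit function theorem, for large $a$ there is a simple real zero in each of the $2^N$ open orthants of $\R^N$. By B\'ezout's theorem there are no other zeros.

The \textbf{pattern} of a fixed point $z$ of $f^N$ is the sequence $\epsilon_n=\ell(f^n(z))\bmod2$, for $n\in\Z/N\Z$. If $\ell(z)=\infty$, the pattern is the symbol $\infty$.

\begin{proposition}\label{prop.count}
At most $2^{N/2}$ fixed points of $f^N$ have the same pattern.
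\end{proposition}

\begin{proof}
By Lemma \ref{lem.cont}, the pattern is locally constant on $\{(a',z):a'\ge a,\ \Phi_{a'}(z)=0\}$. Hence the number of complex zeros with a given pattern, counted with multiplicity, does not depend on $a'$. We count them for large $a'$, where zeros correspond to sequences of signs $\sigma\in\{+,-\}^{\Z/N\Z}$.

Only one sequence has pattern $\infty$. For the others, $\epsilon_n=1$ if and only if $\sigma_n=+$ and $\epsilon_{n+1}=0$. So the pattern determines $\sigma_n$ whenever $\epsilon_{n+1}=0$. Two consecutive terms of a pattern are never both equal to $1$, so at most $N/2$ signs remain free.
\end{proof}

\begin{proposition}\label{prop.entropy}
We have $\htop(f)>\frac12\log2$.
\end{proposition}

\begin{proof}
Consider the pairs $(a',z)$ such that $a'\ge a$, the point $z$ has a bounded real orbit, and $x_0=0\le x_{-1}$. By Lemma \ref{lem.fold}, for these pairs $x_2<0$ and $\ell(f^3(z))$ is finite and even, and it vanishes for large $a'$. Since $\ell$ is upper semicontinuous, by compactness there is $L\ge4$ such that $\ell(f^3(z))\le L$ for all of them.

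Let $\Sigma\subset\{+,-\}^\Z$ be the subshift obtained by forbidding the words $(-,+^k,-)$ with $k$ even and $0\le k\le L$. Its periodic points are dense. It contains all concatenations of the blocks $(-,+^k)$ with $k$ odd or $k>L$. The sum of $2^{-(k+1)/2}$ over the odd $k$ equals $1$, so the sum over all these blocks is larger than $1$. Hence the entropy of $\Sigma$ is larger than $\frac12\log2$.

We claim that if $a'\ge a$, $\sigma\in\Sigma$, and a bounded real orbit verifies $\sigma_nx_n\ge0$ for all $n$, then no $x_n$ vanishes. Let $k_n$ be the number of consecutive signs $+$ in $\sigma$ starting at position $n$. If $\ell(f^n(z))$ is finite, then so is $k_n$, and $x_{n+k_n}\le0$. By Lemma \ref{lem.key},
\[
\ell(f^n(z))-k_n\in\{0,2,4\}.
\]
Suppose that $x_0=0$. If $x_{-1}<0$, then $\sigma_{-1}=-$ and $k_0\in\{0,2,4\}$. If $x_{-1}\ge0$, then $\sigma_2=-$ and $k_3\le L$ is even. In both cases $\sigma$ contains a forbidden word, and the claim follows.

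Let $\sigma\in\Sigma$ have period $N$. By the claim, for $a'\ge a$ the real map $\Phi_{a'}$ has no zero on the boundary of the orthant defined by $\sigma$. So its Brouwer degree on this orthant does not depend on $a'$, and it equals $\pm1$. Thus $f$ has a periodic orbit with signs $\sigma$.

The points of $K$ which verify $\sigma_nx_n\ge0$ for all $n$, for some $\sigma\in\Sigma$, form a compact invariant set disjoint from $\{x=0\}$. On this set the sequence of signs is continuous, and it defines a factor map onto $\Sigma$.
\end{proof}

\section{Homoclinic relation for measures with large entropy}\label{sec.hom}

This section is devoted to the following result.

\begin{theorem}\label{thm.hom}
Every ergodic measure $\mu$ with $h_\mu(f)>\frac12\log2$ is homoclinically related to $P$.
\end{theorem}

Fix such a measure. By Theorem \ref{thm.katok} and Ruelle's inequality, there is a horseshoe $\Lambda$ with entropy larger than $\frac12\log2$ whose periodic orbits are homoclinically related to $\mu$ and verify $\lambda^+>\frac12\log2$.

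\begin{lemma}\label{lem.unstable}
There is an odd periodic point $p\in\Lambda$ such that $W^u(\cO(p))\pitchfork W^s(P)\neq\emptyset$.
\end{lemma}

\begin{proof}
Cover $\Lambda$ by finitely many sets which are smaller than the scale of its local product structure. For some large $N$, one of them contains more than $2^{N/2}+1$ fixed points of $f^N$. By Proposition \ref{prop.count}, two of these points, $p,q\ne P$, have different patterns. Neither pattern is $\infty$, by item 1 of Lemma \ref{lem.real}. The unstable manifold of each of these two points meets the stable manifold of the other.

After iterating, and exchanging $p$ and $q$ if needed, we may assume that $p$ is odd and $q$ is even. By Lemma \ref{lem.cont}, all points close to $p$ are odd and all points close to $q$ are even. Since $W^u(p)$ accumulates on $q$, for every $z\in\Lambda$ close to $p$ the curve $W^u(z)$ contains points of both parities.

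By item 3 of Lemma \ref{lem.real}, a point of $W^u(z)$ either belongs to $\cD$ or has $x_0<0$. So the parity is locally constant on $W^u(z)\cap\{\ell<\infty\}$. By connectedness, $W^u(z)$ contains a point with $\ell=\infty$, and this point is in $W^s(P)$. We conclude with Corollary \ref{cor.cross}.
\end{proof}

\begin{lemma}\label{lem.wiman}
The curve $W^s(p)$ is unbounded.
\end{lemma}

\begin{proof}
Let $N$ be the period of $p$ and $\kappa$ its stable multiplier. Then $|\kappa|=b^Ne^{-N\lambda^+(p)}<(3\sqrt2)^{-N}$. The complex stable manifold has an entire parametrization $\phi:\C\to\C^2$ such that $\phi(\R)=W^s(p)$ and $\phi(t/\kappa)=f^{-N}(\phi(t))$. Since $f^{-1}$ has degree $2$, we have $\log\|\phi(t)\|\le C2^{jN}$ for $|t|\le|\kappa|^{-j}$ and $j\ge0$. So the coordinates of $\phi$ have order at most $\log2/\log(3\sqrt2)<\frac12$.

By Wiman's theorem \cite[Chapter 3]{boas}, a nonconstant entire function of order less than $\frac12$ has minimum modulus tending to infinity along a sequence of circles $|t|=t_j\to\infty$. Hence $\phi$ is unbounded on $\R$.
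\end{proof}

We now show that an arc of $W^u(P)$ bounds $K$ from the right.

\begin{lemma}\label{lem.graph}
There are $y_*\le-\eta$ and a continuous function $\psi:[y_*,\alpha]\to\R$, with $\psi(\alpha)=\alpha$, such that the graph $\{(\psi(y),y)\}$ is contained in $W^u(P)$. Moreover, every $(x,y)\in K$ verifies
\[
x\le\psi(y)\ \text{ if }y_*\le y\le\alpha,\qquad x\le\alpha\ \text{ if }y\ge\alpha.
\]
\end{lemma}

\begin{proof}
Parametrize $W^u(P)$ by $\gamma:\R\to\R^2$, with $\gamma(0)=P$ and $f(\gamma(t))=\gamma(\lambda t)$. The orbit of $\gamma(t)$ is given by $x_n(t)=x_0(\lambda^nt)$, and we normalize $x_0'(0)=1$. For each $t$ we have $(-1)^nx_n'(t)>0$ when $n$ is close to $-\infty$. Since $x'_{n+1}=-2x_nx_n'+bx'_{n-1}$,
\begin{equation}\label{eq.alt}
\text{if $x_n(t)\ge0$ for all $n<k$, then $(-1)^nx_n'(t)>0$ for all $n\le k$.}
\end{equation}
Let $t_*>0$ be the supremum of the $t$ such that $x_n\ge0$ on $[0,t]$ for all $n\le-3$. If $t_*=\infty$, then by rescaling $x_n(t)\ge0$ for all $n\in\Z$ and $t>0$. By \eqref{eq.alt} we would have $x_1(t)<\alpha<x_0(t)$, which contradicts item 2 of Lemma \ref{lem.real}. So $t_*$ is finite.

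On $[0,t_*]$, the functions $x_n$ with $n\le-2$ even are increasing, so they are at least $\alpha$. By \eqref{eq.alt} again, the functions $x_n$ with $n\le-1$ odd are strictly decreasing. In particular $x_{-3-2j}(t_*)=x_{-3}(\lambda^{-2j}t_*)>x_{-3}(t_*)$ for $j\ge1$. By maximality, $x_{-3}(t_*)=0$. Item 3 of Lemma \ref{lem.real} and item 1 of Lemma \ref{lem.fold}, applied to $f^{-3}(\gamma(t_*))$, give $y_*:=x_{-1}(t_*)\le-\eta$. So $\gamma([0,t_*])$ is a graph over $[y_*,\alpha]$.

Let $z=(x,y)\in K$ with $y\ge y_*$. Put $\tilde z=(\psi(y),y)$ if $y\le\alpha$, and $\tilde z=P$ otherwise. The differences $d_n=x_n-\tilde x_n$ verify
\[
bd_{n-1}=d_{n+1}+(2\tilde x_n+d_n)d_n.
\]
We have $\tilde x_n\ge0$ for $n\le-2$. Also, either $d_{-1}=0$, or $d_{-1}$ and $\tilde x_{-1}$ are both positive. If $d_0>0$, induction gives $d_n\ge0$ and $bd_{n-1}\ge d_{n+1}$ for all $n\le-1$. Then $d_{-2j}\ge b^{-j}d_0$. This is impossible, because both backward orbits are bounded.
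\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.hom}]
Consider the compact set
\[
V=\{(x,y):\ y_*\le y\le\alpha,\ 0\le x\le\psi(y)\}.
\]
It has the following three properties.

\emph{(i) $V\subset\cD$.} If $(x,y)\in V$, then $(\psi(y),y)\in\cD$ by item 3 of Lemma \ref{lem.real}. Since $x_{-2}=(x+y^2-a)/b$ increases with $x$, also $(x,y)\in\cD$.

\emph{(ii) Every odd point of $\partial V$ is in $W^u(P)$.} A point of $V$ with $x=0$, $y=y_*$ or $y=\alpha$ is not odd. This follows, respectively, from Lemma \ref{lem.key}, item 2 of Lemma \ref{lem.fold}, and item 2 of Lemma \ref{lem.real}. The other boundary points lie on the graph of $\psi$.

\emph{(iii) Every odd point $(x,y)\in K$ is in $V$.} We have $x\ge0$, and $y>y_*$ by item 2 of Lemma \ref{lem.fold}. If $y\ge\alpha$, then $x\le\alpha$ by Lemma \ref{lem.graph}, which contradicts item 2 of Lemma \ref{lem.real}. So $y<\alpha$, and Lemma \ref{lem.graph} gives $x\le\psi(y)$.

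Let $p$ be given by Lemma \ref{lem.unstable}. Take $z\in\Lambda$ close to $p$, with a dense forward orbit in $\Lambda$. Then $z$ is odd, so $z\in V$. By Lemma \ref{lem.wiman} and the continuity of compact parts of stable manifolds, $W^s(z)\not\subset V$. Hence there is an arc of $W^s(z)$ inside $V$ which joins $z$ to a point $w\in\partial V$.

This arc is disjoint from $W^s(P)$, so $\ell$ is finite on it. By (i) and Lemma \ref{lem.cont}, the point $w$ is odd, and by (ii) it belongs to $W^u(P)$. Corollary \ref{cor.cross} gives $W^s(\cO(p))\pitchfork W^u(P)\ne\emptyset$. Together with Lemma \ref{lem.unstable}, this shows that $\mu\sim\cO(p)\sim P$.
\end{proof}

\section{Proof of Theorem \ref{thm.A}}\label{sec.A}

By \cite{newhouse} there is a m.m.e., and almost every ergodic component of a m.m.e. is a m.m.e. By Proposition \ref{prop.entropy} and Theorem \ref{thm.hom}, every ergodic m.m.e. is homoclinically related to the fixed point $P$. All the conclusions now follow from Theorem \ref{thm.criterion}. \qed

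\section{Invariant manifolds near an interval map: proof of Theorem \ref{thm.C}}\label{sec.C}

Let $F_j\to G$ be disc maps of $B$, and let $\mu_j,\nu_j$ be ergodic m.m.e. of $F_j$. By Theorem \ref{thm.criterion}, it is enough to prove that $\mu_j\sim\nu_j$ for large $j$.

Let $h=\htop(g)$ and let $m$ be the m.m.e. of $g$. It is ergodic and has no atoms. By Ruelle's inequality, $g'\ne0$ at $m$-almost every point. The \textbf{lift} of a point $y\in I$ is $\hat y=(g(y),y)$, and we use the same notation for sets and measures. The invariant measures of $G$ are the lifts of those of $g$, and the sets $F_j(B)$ converge to the curve $\hat I$.

We first recall why $\liminf\htop(F_j)\ge h$. By Misiurewicz's theorem \cite{misiurewicz}, there are $n$ and disjoint compact intervals $J_1,\dots,J_k$, with $\frac1n\log k$ as close to $h$ as we wish, such that $g^n$ sends the two endpoints of each $J_i$ strictly to opposite sides of $J_1\cup\dots\cup J_k$. For large $j$, if a path crosses one strip $J_i\times I'$, then its image by $F_j^n$ crosses all of them. Hence $\htop(F_j)\ge\frac1n\log k$.

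By item 2 of Theorem \ref{thm.yomdin}, both $\mu_j$ and $\nu_j$ converge to $\hat m$. By Theorem \ref{thm.katok}, for large $j$ we can choose horseshoes $\Lambda_j,\Lambda_j'$ with entropy larger than $h/2$, and periodic orbits $\cO_j\subset\Lambda_j$ and $\cO_j'\subset\Lambda_j'$, such that:
\begin{itemize}
\item $\cO_j\sim\mu_j$ and $\cO_j'\sim\nu_j$;
\item the invariant measures on $\cO_j$ and on $\cO_j'$ converge to $\hat m$.
\end{itemize}

\begin{lemma}\label{lem.longu}
After passing to a subsequence, $m$-almost every $y$ has a neighborhood $U$ with the following property: for every large $j$, some arc of $W^u(\cO_j)$ has a $y$-projection that contains $U$.
\end{lemma}

\begin{proof}
Take $\varepsilon$ from item 1 of Theorem \ref{thm.yomdin}, for $\chi=h/4$. Cover $B$ by $k$ sets of diameter less than $\varepsilon$. Let $X_j$ be the set of $z\in\cO_j$ such that $\operatorname{diam}W^u(z)\ge\varepsilon$, and let $\tau_j=\#X_j/\#\cO_j$.

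For $z\in\cO_j$, the set $\overline{W^u(z)}$ is covered by $C_jk^{\tau_jn}$ $(n,\varepsilon)$-Bowen balls, because it has to be subdivided only when the orbit of $z$ visits $X_j$. These finitely many sets cover $\Lambda_j$. Hence $h/2\le\tau_j\log k+h/4$, and $\tau_j$ is bounded away from zero.

It follows that the closed set of accumulation points of sequences $z_j\in X_j$ has positive $\hat m$-measure. Choose a point $\hat y_0$ in it such that every one-sided neighborhood of $y_0$ has positive $m$-measure. This excludes only countably many points of $\operatorname{supp}m$. Pass to a subsequence such that $z_j\to\hat y_0$.

Since $W^u(z_j)\subset F_j(B)$, its $y$-projection is an interval whose length is bounded away from zero. Along a further subsequence these intervals converge to a nontrivial interval containing $y_0$. So for large $j$ they contain a fixed compact interval $J$ with $m(J)>0$.

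By ergodicity, $m$-almost every $y$ is in the interior of some $g^n(J)$. Take $y_1,y_2\in J$ with $g^n(y_1)<y<g^n(y_2)$. The curves $W^u(z_j)$ contain points converging to $\hat y_1$ and to $\hat y_2$. The images of these points by $F_j^n$ are the endpoints of the required arcs.
\end{proof}

Let $C\ge2$ bound the first and second derivatives of all the $F_j$. We say that $z\in\cO_j'$ is \textbf{good} if
\[
w_n:=\|DF_j^n(z)|_{E^u}\|\ge C^{-n}\quad\text{for all }n\ge0.
\]
On $\cO_j'$, the function $\log\|DF_j|_{E^u}\|+\log C$ is at most $2\log C$, and its average is at least $\log C$. By Pliss lemma (see \cite[Lemma 3.1]{CP}), at least half of the points of $\cO_j'$ are good.

The next lemma is a version of the stable manifold theorems of \cite{BC,CP}. We include a proof, since the constants must not depend on $F_j^{-1}$.

\begin{lemma}\label{lem.longs}
There are $t_0,C_1>0$ such that, for large $j$ and every good $z\in\cO_j'$, there is a path $\zeta:[-t_0,t_0]\to W^s(z)$ with
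\[
\|\zeta(t)-z-tv\|\le C_1t^2,\qquad\text{where }1\le\|v\|\le C_1.
\]
The horizontal component of $v$ tends to $0$ as $j\to\infty$, uniformly in $z$.
\end{lemma}

\begin{proof}
Let $\theta=C^{-4}$ and $\delta=\sup|\det DF_j|$. Since $\delta\to0$, we may assume that $\delta\le\theta^2$. At $F_j^n(z)$ take orthonormal coordinates $(u_n,s_n)$ whose first axis is $E^u$. These points are at a definite distance from $\partial B$. The dynamics reads
\[
u_{n+1}=\frac{w_{n+1}}{w_n}u_n+c_ns_n+U_n,\qquad s_{n+1}=\delta_n\frac{w_n}{w_{n+1}}s_n+S_n.
\]
Here $|c_n|\le C$ and $|\delta_n|\le\delta$. The functions $U_n,S_n$ of $(u_n,s_n)$ vanish to second order at $0$ and have uniformly bounded second derivatives. We look for an orbit with $s_0=t$ as a solution of
\begin{align*}
s_n&=\frac{\delta_0\cdots\delta_{n-1}}{w_n}\,t+\sum_{k<n}\delta_{k+1}\cdots\delta_{n-1}\frac{w_{k+1}}{w_n}S_k,\\
u_n&=-\sum_{k\ge n}\frac{w_n}{w_{k+1}}(c_ks_k+U_k).
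\end{align*}
First regard $U_k,S_k$ as given numbers with $|U_k|,|S_k|\le A\theta^{2k}$, and put $A'=|t|+2\theta^{-2}A$. Since $C^{-n}\le w_n\le C^n$, these formulas give
\[
|s_n|\le(C^2\theta^2)^nA',\qquad|u_n|\le4C^2(C^4\theta^2)^nA'=4C^2\theta^nA'.
\]
Now use the norm $\sup_n\theta^{-n}\|(u_n,s_n)\|$. On the ball of radius $\rho$, the nonlinear terms verify the bound above with $A=O(\rho^2)$, and their Lipschitz constant for these weights is $O(\rho)$. By the contraction principle there is $t_0>0$, independent of $j$ and $z$, such that for $|t|\le t_0$ there is a solution of norm $O(|t|)$, continuous in $t$. It differs by $O(t^2)$ from the solution with $U_k=S_k=0$. Its initial point $\zeta(t)$ is in $W^s(z)$.

Let $v$ be the initial vector of the solution with $U_k=S_k=0$ and $t=1$. For this solution $|s_n|\le(C\delta)^n$, so $u_1$ and $s_1$ are $O(\delta)$. Thus $\|DF_j(z)v\|\to0$. The second coordinate of $DG(z)v$ is the horizontal component of $v$, and the last claim follows.
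\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.C}]
Along the subsequence of Lemma \ref{lem.longu}, the accumulation points of good points form a set of $\hat m$-measure at least $\frac12$. Choose $\hat y_1$ in this set such that $g'(y_1)\ne0$ and $y_1$ has a neighborhood $U$ as in Lemma \ref{lem.longu}. We may take for $U$ a compact interval inside $I$. Pass to a subsequence with good points $z_j\to\hat y_1$ whose vectors $v_j$ converge to $(0,\beta)$, where $|\beta|\ge1$.

On the strip $\{y\in U\}$ use the coordinates $(X,y)$, where $X=x-g(y)$. By Lemma \ref{lem.longu}, an arc of $W^u(\cO_j)$ crosses the strip from bottom to top. Since it lies in $F_j(B)$, we have $X=o(1)$ on it. By Lemma \ref{lem.longs},
\[
X(\zeta_j(t))=-g'(y_1)\beta t+O(t^2)+o(1).
\]
Fix a small $t_1>0$. For large $j$, the path $\zeta_j([-t_1,t_1])$ lies in the interior of the strip, and the values of $X$ at its endpoints have opposite signs and are bounded away from zero. So it meets the unstable arc, and so does every path $C^0$-close to it. By Corollary \ref{cor.cross}, applied to $\Lambda_j'$,
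\[
W^s(\cO_j')\pitchfork W^u(\cO_j)\ne\emptyset.
\]
The argument applies to any subsequence of $(F_j)$, so this holds for every large $j$. Exchanging the roles of $\cO_j$ and $\cO_j'$, we conclude that $\mu_j\sim\cO_j\sim\cO_j'\sim\nu_j$.
\end{proof}

\section{Strongly dissipative H\'enon maps: proof of Theorem \ref{thm.B}}\label{sec.B}

In this section all maps have the form $F(x,y)=(F^1(x,y),x)$, and renormalization means period doubling. Recall that a real analytic unimodal map $g$ is of one of the following types (see \cite{MvS}):
\begin{enumerate}
\item[(I)] $g$ has positive entropy, and then it has a unique m.m.e. by \cite{hofbauer};
\item[(II)] $g$ has finitely many periodic points;
\item[(III)] $g$ is infinitely renormalizable.
\end{enumerate}
We will also use the following elementary fact.
\begin{enumerate}
\item[$(*)$] If $F_j\to G$, then any Hausdorff limit of transitive compact invariant sets of $F_j$ is the lift of a chain transitive set of $g$.
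\end{enumerate}
Theorem \ref{thm.C} deals with type (I). We now consider the other two.

\subsection*{Finitely many periodic points}

\begin{lemma}\label{lem.zero}
If $g$ has finitely many periodic points and $F_j\to G$ are disc maps, then $\htop(F_j)=0$ for large $j$.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, $F_j$ has a horseshoe $\Lambda_j$. By \cite{BF}, if the periodic points of an interval map form a closed set, then every chain recurrent point is periodic. By $(*)$, we may assume that $\Lambda_j$ converges to the lift of one periodic orbit, of period $k$. If $g'$ vanishes somewhere on this orbit, then an iterate of $F_j$ is a contraction near its lift, which is impossible. So $|g'|>2c$ on the orbit, for some $c\in(0,\frac12)$.

Take two points of $\Lambda_j$ close to the same point of the lifted orbit. The differences $d_n$ of the first coordinates of their iterates verify $d_{n+1}=A_nd_n+B_nd_{n-1}$ for $n\in\Z$. For large $j$ we have $|A_n|\ge2c$ and $|B_n|\le c^2$, and the sign of $A_n$ is $k$-periodic.

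If $|d_n|<c|d_{n-1}|$, then $|d_{n-1}|<c|d_{n-2}|$, and by induction $d_n$ is unbounded in the past. Hence $|d_n|\ge c|d_{n-1}|$ for all $n$. It follows that $d_0\ne0$ for distinct points, and that $d_{n+1}$ has the sign of $A_nd_n$. So the first coordinate orders this piece of $\Lambda_j$, and $F_j^{2k}$ preserves the order. Then $F_j^{2k}$ fixes every periodic point of $\Lambda_j$, a contradiction.
\end{proof}

\subsection*{Renormalization}

Let $g$ be infinitely renormalizable, with negative Schwarzian derivative and a maximum at $c$. Its \textbf{core} is $[g^2(c),g(c)]$, and we put $J=[g^2(c),g^4(c)]$. The core has arbitrarily small neighborhoods $I$ with $g(I)\subset\operatorname{int}I$. We regard maps close to $G$ as maps of a rectangle $I\times I'$.

\begin{theorem}[Sections 3 and 4 in \cite{CLM}]\label{thm.clm}
Let $g_*$ be the Feigenbaum fixed point. Consider real holomorphic maps on a suitable complex neighborhood of the rectangle, with the uniform norm.
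\begin{enumerate}
\item Let $g$ be $g_*$, an infinitely renormalizable quadratic polynomial, or one of its renormalizations. Near $G$ there is a continuous operator
\[
\cR F=H_F\circ F^2\circ H_F^{-1},\qquad H_F(x,y)=\big(A_F(F^1(x,y)),\,A_F(y)\big).
\]
Here $A_F$ is affine and depends continuously on $F$, and $H_F$ is a diffeomorphism near $g(J)\times J$. On degenerate maps $\cR$ is the unimodal renormalization, and $\cR^nG\to G_*$.
\item The map $G_*$ is a hyperbolic fixed point of $\cR$. Its local unstable manifold is a curve of degenerate unimodal maps, and $G_*$ is the only infinitely renormalizable map on this curve.
\end{enumerate}
\end{theorem}

If the Jacobian of $F$ does not vanish, the same holds for $\cR F$. Because of its form, $\cR F$ is then a disc map.

\begin{lemma}\label{lem.renorm}
Let $g$ be as in item 1 of Theorem \ref{thm.clm}, and let $F$ be close to $G$. There is a bijection from the ergodic measures of $F$ with positive entropy onto those of $\cR F$, which multiplies the entropy by $2$.
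\end{lemma}

\begin{proof}
The intervals $J$ and $g(J)$ are disjoint and are exchanged by $g$. Outside of them, the chain recurrent set of $g$ consists of hyperbolic fixed points. By $(*)$, an ergodic measure of $F$ with positive entropy is supported near the lift of $J\cup g(J)$. So it is equal to $\frac12(\mu'+F_*\mu')$, for a unique $F^2$-ergodic measure $\mu'$ supported near $\hat J$.

In the same way, the ergodic measures of $\cR F$ with positive entropy are supported near the lift of the core of the renormalization of $g$. This lift is $H_G(\hat J)$. Hence $\mu'\mapsto(H_F)_*\mu'$ gives the bijection.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.B}]
Suppose that there are maps $f_j=f_{a_j,b_j}$, with $b_j\to0$, which have positive entropy and at least two ergodic m.m.e. By Devaney and Nitecki \cite{DN}, the set $K$ is empty if $a<-\frac14(1+|b|)^2$, and $f|_K$ is a full shift if $a>\frac14(5+2\sqrt5)(1+|b|)^2$. So we may assume that $a_j\to a$.

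The disc maps $\tilde f_j$ of Section \ref{sec.cutoff} converge to the degenerate map of $g(x)=a-\omega(x)$. Apart from a sink, $g$ has the same ergodic measures as $x\mapsto a-x^2$. If this polynomial is of type (I), or if $a>2$, then $g$ has positive entropy and a unique m.m.e., which contradicts Theorem \ref{thm.C}. If it is of type (II), or if $a<-\frac14$, we contradict Lemma \ref{lem.zero}. So it is of type (III).

Fix a small neighborhood $\mathcal U$ of $G_*$ on which Lemma \ref{lem.renorm} holds and the topological entropy is bounded. By Theorem \ref{thm.clm} there is $n_0$ such that the maps $F_j=\cR^{n_0}f_j$ converge to a map whose forward $\cR$-orbit stays in $\mathcal U$. By Lemma \ref{lem.renorm}, applied $n_0$ times, $F_j$ has positive entropy and two ergodic m.m.e. for large $j$. As long as the $\cR$-orbit of $F_j$ stays in $\mathcal U$, these properties persist and the entropy doubles at each step. Hence the orbit leaves $\mathcal U$. Let $F_j'$ be its last element before the first exit.

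The exit times tend to infinity. By hyperbolicity, a subsequence of $(F_j')$ converges to a point $G'$ of the local unstable manifold of $G_*$. Since $\cR F_j'\notin\mathcal U$, we have $G'\ne G_*$. So $G'$ comes from a unimodal map of type (I) or (II). By Cauchy's estimates, $F_j'\to G'$ in the $C^\infty$ topology on the real rectangle. This contradicts Theorem \ref{thm.C} in the first case and Lemma \ref{lem.zero} in the second.
\end{proof}

\end{document}
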